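\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pa}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\mg}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
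\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Weak soliton resolution for Klein-Gordon systems]{A weak soliton resolution for systems of nonlinear Klein-Gordon equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the large time behavior of arbitrary global solutions to nonlinear Klein-Gordon systems. Every such solution splits, in the energy norm, into a free wave and finitely many pieces of width $o(t)$ moving at distinct constant velocities. Along any sequence of times tending to infinity, a subsequence resolves in $L^{p+1}$ into finitely many entire solutions which emit no radiation. Neither symmetry nor a restriction on the energy is assumed. The equations covered include the focusing cubic equation in two and three dimensions and the quadratic system in four and five dimensions.

The proof rests on the fact that the energy-momentum tensor of a global solution is nonnegative at large scales, up to a power-small error. This holds for mass-subcritical powers as well, and it removes the radial symmetry from blow-up results for the quadratic system.
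\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

We study the system of nonlinear Klein-Gordon equations
\begin{equation}\label{nlkg}\tag{NLKG}
\pa_t^2u-\Delta u+M^2u=f(u),\qquad (t,x)\in\R_+\times\R^N .
\end{equation}
Here $u$ is $\R^d$-valued, $M$ is a diagonal matrix with positive entries, and $f=\n F$. The function $F\in C^2(\R^d)\cap C^3(\R^d\setminus\{0\})$ is positively homogeneous of degree $p+1$ and may change sign. Throughout the paper
\begin{equation}\label{p1}
1<p\le 1+\frac4{N-1}\qquad(1<p<\infty\text{ if }N=1).
\end{equation}
We write $\vec u=(u,\pa_tu)$ and work in $\cH=H^1\times L^2$ with
\[
\norm{\vec u}_{\cH}^2=\int h(u)\,dx,\qquad h(u)=|\pa_tu|^2+|\n u|^2+|Mu|^2 .
\]
The energy $E=\int e\,dx$ and the momentum $P=\int j\,dx$ are conserved, where
\[
e=\tfrac12h(u)-F(u),\qquad j_i=-\pa_tu\cdot\pa_iu .
\]

Two examples are of particular interest. One is the real or complex focusing equation
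\begin{equation}\label{single}
\pa_t^2u-\Delta u+u=|u|^{p-1}u .
\end{equation}
The other is the quadratic system
\begin{equation}\label{quad}
\pa_t^2u_1-\Delta u_1+u_1=\overline{u_1}u_2,\qquad \pa_t^2u_2-\Delta u_2+\kappa^2u_2=u_1^2,\qquad N\le5 .
\end{equation}
It takes the form \eqref{nlkg} with $u=(u_1,u_2/\sqrt2)\in\C^2$, $F=\frac12\re(\overline{u_1}^2u_2)$ and $p=2$.

The stability of ground state standing waves of \eqref{single} was analyzed by Shatah \cite{Sh} and by Shatah and Strauss \cite{ShS}. Ohta and Todorova \cite{OT} showed that the unstable ones are unstable by blow-up. Miyazaki \cite{Mi} obtained the corresponding theorems for \eqref{quad}, under the mass resonance condition $\kappa=2$ if $N=2,3$, and Ohta \cite{Oh} treated other mass ratios. The proofs in \cite{OT,Mi} show that a \emph{radial} global solution cannot keep its virial functional uniformly negative. This is a first piece of information on a much wider question: what does an arbitrary global solution look like at large times? The soliton resolution conjecture predicts a free wave plus finitely many localized waves in uniform motion.

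For \eqref{single}, the answer is known at low energy. Real global solutions below the ground state scatter, by Ibrahim, Masmoudi and Nakanishi \cite{IMN} for $p>1+4/N$ and by Killip, Stovall and Visan \cite{KSV} for $N=2$, $p=3$. Nakanishi and Schlag \cite{NS} reached energies slightly above the ground state for $N=p=3$. Multi-solitons were constructed by C\^ote and Mu\~noz \cite{CM}. At arbitrary energy, resolution theorems are available with damping \cite{BRS,CMY} and for the energy-critical wave equation \cite{DJKM}. Weak forms of the conjecture, in which the localized waves are not identified, go back to Tao \cite{Tao}. He obtained a compact attractor for bounded solutions of Schr\"odinger equations when $N\ge5$, with no law of motion for the pieces. Soffer and Wu \cite{SW} split solutions of Klein-Gordon equations into a free part and a part weakly localized around the origin. Their localization uses spatial decay of the interaction, which for \eqref{nlkg} has to come from radial symmetry.

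Our aim is a weak resolution theorem for \eqref{nlkg} at all energies, without symmetry, in low dimensions, and including the uniform motion of the pieces.

\subsection{Main results}

A \emph{global solution} is a solution with $\vec u\in C([0,\infty),\cH)$. A \emph{free solution} is a finite energy solution of \eqref{nlkg} with $f=0$. In the first two theorems we assume, in addition to \eqref{p1},
\begin{equation}\label{p2}
p\ge\max\Bigl(2,\,1+\frac4N\Bigr).
\end{equation}
This allows $p\ge5$ for $N=1$, $3\le p\le5$ for $N=2$, $7/3\le p\le3$ for $N=3$, and the system \eqref{quad} with any $\kappa>0$ for $N=4,5$.

\begin{theorem}\label{thm:1}
Assume \eqref{p2}. There is $E_*>0$, depending only on the equation, with the following property. For every global solution $u$ there exist a unique free solution $u_L$, an integer $J\ge0$, distinct velocities $v_1,\dots,v_J$ with $|v_i|<1$, and energies $E_1,\dots,E_J\ge E_*$ such that
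\[
\lim_{t\to\infty}\Bigl\|\vec u(t)-\vec u_L(t)-\sum_{i=1}^J\vec\phi_i(t)\Bigr\|_{\cH}=0 .
\]
Here $\vec\phi_i(t)\in\cH$ is supported in $\{|x-v_it|\le R(t)\}$, where $R(t)=o(t)$, and
\[
E(\vec\phi_i(t))\to E_i,\qquad P(\vec\phi_i(t))\to E_iv_i,\qquad E(\vec u)=\frac12\norm{\vec u_L}_{\cH}^2+\sum_{i=1}^JE_i .
\]
\end{theorem}

The second theorem looks inside the pieces $\vec\phi_i$.

\begin{definition}\label{def:nr}
A solution $U$ with $\vec U\in C(\R,\cH)$ is called non-radiating with velocity $v$ if, for every $\e>0$,
\[
\lim_{t\to\pm\infty}\int_{|x-vt|\ge\e|t|}h(U)(t,x)\,dx=0 .
\]
\end{definition}

\begin{theorem}\label{thm:2}
Assume \eqref{p2}, and let $u$ be a global solution. Every sequence $t_n\to\infty$ has a subsequence along which
\[
\lim_{n\to\infty}\Bigl\|u(t_n)-\sum_{k=1}^{k_0}U^k(0,\cdot-x_n^k)\Bigr\|_{L^{p+1}}=0
\]
for some $0\le k_0\le E(\vec u)/E_*$. Each $U^k$ is a non-radiating solution with a velocity $v^k\in\{v_1,\dots,v_J\}$ and energy at least $E_*$. Moreover, $x_n^k/t_n\to v^k$, and $|x_n^k-x_n^l|\to\infty$ for $k\ne l$.
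\end{theorem}

Both theorems depend on the next one, which needs only \eqref{p1}. Put
\[
\cL=|\pa_tu|^2-e,\qquad S_{ik}=\pa_iu\cdot\pa_ku+\delta_{ik}\cL .
\]

\begin{theorem}\label{thm:3}
For every global solution there is a nonnegative measure $\mu$ on $\{|y|\le1\}$ such that, for all bounded continuous $g$,
\begin{gather*}
\lim_{t\to\infty}\int g(x/t)\,(e,j)(t,x)\,dx=\int g(y)\,(1,y)\,d\mu(y),\\
\lim_{T\to\infty}\frac1T\int_0^T\!\!\int g(x/t)S_{ik}\,dx\,dt=\int g(y)y_iy_k\,d\mu(y).
\end{gather*}
\end{theorem}

We finally return to \eqref{quad}. With $\Sigma=\diag(1,2)$, its standing waves are the solutions $e^{i\omega t\Sigma}\phi$, and its conserved charge is $Q=\re(\pa_tu,i\Sigma u)_{L^2}$. For $|\omega|<\min(1,\kappa/2)$, set
\begin{gather*}
K(\phi)=2\norm{\n\phi}_{L^2}^2-N\int F(\phi)\,dx,\\
d_\omega=\inf\Bigl\{E(\phi,0)-\frac{\omega^2}2\norm{\Sigma\phi}_{L^2}^2\ :\ \phi\in H^1\setminus\{0\},\ K(\phi)=0\Bigr\}.
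\end{gather*}
A standing wave is \emph{strongly blow-up unstable} if its initial data are a limit in $\cH$ of data whose solutions blow up in finite time.

\begin{corollary}\label{cor}
The following hold for \eqref{quad}, with no symmetry assumption.
\begin{enumerate}
\item[(i)] Let $N=4,5$ and $|\omega|<\min(1,\kappa/2)$. If $E-\omega Q<d_\omega$ and $K(u(0))<0$, then $u$ blows up in finite time.
\item[(ii)] Let $N=2,3$ and $\kappa=2$. If $(6-N)E<2\sqrt{5-N}\,|Q|$, then $u$ blows up in finite time. Every nonzero standing wave with $|\omega|=1/\sqrt{5-N}$ and $\phi\in H^1(\R^N,\C^2)$ is strongly blow-up unstable.
\end{enumerate}
\end{corollary}

\begin{remark}
The full soliton resolution conjecture is not proved here. We do not classify the non-radiating solutions, which would require excluding breathers. Nor do we show that the profiles $U^k$ carry all the energy of the pieces $\vec\phi_i$.
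\end{remark}

\begin{remark}
Theorem \ref{thm:1} fails for \eqref{quad} when $N\le3$ and $\kappa=2$. By scaling, there are then standing waves with energy comparable to $(1-\omega^2)^{2-N/2}$, so no $E_*>0$ exists. The restriction $p\ge2$ is used only to estimate the linearized equation.
\end{remark}

\subsection{The key of the proofs}

The energy-momentum tensor
\[
\Theta=\begin{pmatrix}e&j^{\,t}\\ j&S\end{pmatrix}
\]
is divergence free. If it were nonnegative as a matrix, every convex weight would give a monotone quantity. In the focusing case it is not, because $F(u)$ acts as a tension. For a soliton at rest the total stress nevertheless vanishes; this is the Pohozaev identity, or von Laue's theorem. Proposition \ref{prop:pos} is a substitute valid for all global solutions: averages of $\Theta$ at scale $L$ are bounded below by $-CL^{-\delta}$.

To prove it, we move each hyperplane by $O(L^{1/2})$, according to a maximization problem, to a place where little energy is present. There the tension is negligible, and the error caused by the motion of the hyperplane has a favorable sign. This is related to the slope-constrained projection by which Yang \cite{Y} recently proved non-radial blow-up for the cubic Schr\"odinger equation; see also \cite{Y2}.

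Since $L^{-\delta}$ is summable over dyadic scales, the weights $t\,g(x/t)$ yield Theorem \ref{thm:3}. Here and in the proof of Theorem \ref{thm:1} we adapt the method of asymptotic velocities of Graf \cite{Gr} and Derezi\'nski \cite{De} from linear many-body scattering. The propagation estimate \eqref{kato} is of the kind found by Nakanishi \cite{Na} for defocusing equations. Away from the large atoms of $\mu$, we prove scattering by pairing $u$ with solutions of the linearized equation. For Theorem \ref{thm:2}, we apply the positivity on all scales between $L$ and $t_n$ around the point $(t_n,x_n^k)$.

\subsection{Notation}

We put $q=p+1$, $\Box=\pa_t^2-\Delta$, $y=x/t$ and $\Gamma=\n+y\,\pa_t$. The space-time gradient and Hessian are $D$ and $D^2$, and $G:\Theta=\tr(G\Theta)$. We write $\cH^s=H^s\times H^{s-1}$, and $W(t)$ is the free group on $\cH$. The Besov space $B^s_{r,2}$ is abbreviated to $B^s_r$. The norm of $B_r^{1/2}$ is equivalent to $\norm{g}_{L^r}+[g]_r$, where
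\[
[g]_r^2=\int\norm{g(\cdot+z)-g}_{L^r}^2\,|z|^{-N-1}dz .
\]
Constants may depend on $u$ unless we say that they depend only on the equation.

\medskip

Section \ref{sec:2} collects standard estimates and identities. Section \ref{sec:3} contains the positivity of $\Theta$, and Section \ref{sec:4} the proof of Theorem \ref{thm:3}. In Section \ref{sec:5} we study the solution away from the large atoms of $\mu$. The remaining results are proved in Section \ref{sec:6}. Appendix \ref{app} shows that global solutions are bounded.

\section{Preliminary}\label{sec:2}

\subsection{The Cauchy problem}

Let $\cD=(M^2-\Delta)^{1/2}$. For $0\le\vartheta\le1$, the group $e^{it\cD}$ maps $B_{q'}^{s}$ to $B_q^{s-(N+1+\vartheta)(1/2-1/q)}$ with norm $O(|t|^{-(N-1+\vartheta)(1/2-1/q)})$; see \cite{Br,GV2}. Hence
\begin{equation}\label{disp}
\norm{\cD^{-1}e^{it\cD}g}_{B^s_q}\lesssim|t|^{-2/q}\norm{g}_{B^s_{q'}},\qquad
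\norm{\cD^{-1}e^{it\cD}g}_{L^q}\lesssim|t|^{-2/q}\norm{g}_{L^{q'}}
\end{equation}
for $0<|t|\le1$, on taking $\vartheta=0$. If $p\ge1+4/N$, we can choose $\vartheta$ so that the decay exponent is $2/q$, and \eqref{disp} holds for all $t\neq0$. By the $TT^*$ argument, a solution of $(\Box+M^2)\psi=g$ on an interval $I\ni t_0$ satisfies
\begin{equation}\label{str}
\norm{\vec\psi}_{L^\infty\cH^s}+\norm{\vec\psi}_{L^q(B_q^{s-1/2}\times B_q^{s-3/2})}
\lesssim\norm{\vec\psi(t_0)}_{\cH^s}+\norm{g}_{L^{q'}B_{q'}^{s-1/2}+L^1H^{s-1}},
\end{equation}
where $|I|\le1$ is required only if $p<1+4/N$. For $s=1/2$ we use $B^0_q\subset L^q$ and $L^{q'}\subset B^0_{q'}$. H\"older's inequality gives
\begin{equation}\label{nl}
\norm{f(u)}_{B_{q'}^{1/2}}\lesssim\norm{u}_{L^q}^{p-1}\norm{u}_{B_q^{1/2}} .
\end{equation}

We use the following standard facts (cf.\ \cite{GV1}). The system is locally well-posed in $\cH$, with $u\in L^q_{\rm loc}B_q^{1/2}$, uniqueness in $L^\infty\cH$, and propagation speed at most one. Data which are small in $\cH$ give solutions which stay small, by conservation of energy. Cutting off the data, we therefore get, for every global solution,
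\begin{equation}\label{ext}
\lim_{R\to\infty}\ \sup_{t\ge0}\int_{|x|\ge t+R}\bigl(h(u)+|u|^q\bigr)dx=0 .
\end{equation}
If $p\ge1+4/N$ and $\vec u(t_0)\in\cH$ is small in $\cH^{1/2}$, then \eqref{str} and \eqref{nl} show that $u$ exists on $\R$ and
\begin{equation}\label{small}
\norm{u}_{L^q(\R;B_q^{1/2})}\lesssim\norm{\vec u(t_0)}_{\cH}.
\end{equation}

\begin{lemma}\label{lem:bdd}
Every global solution is bounded in $\cH$.
\end{lemma}

The proof is in Appendix \ref{app}. In particular, $h(u)$, $|u|^q$ and $\Theta$ belong to $L^\infty_tL^1_x$.

\subsection{Identities}

The rows of $\Theta$ are divergence free in $(t,x)$ in the sense of distributions. This follows by regularizing in $x$, since $f(u)\in L_{\rm loc}^{q'}B_{q'}^{1/2}$ and $Du\in L_{\rm loc}^qB_q^{-1/2}$ lie in dual spaces. For $\xi=(\xi_0,\xi')\in\R^{1+N}$ we have
\begin{equation}\label{id1}
\Theta(\xi,\xi)=|\xi'\cdot\n u-\xi_0\pa_tu|^2+(|\xi'|^2-\xi_0^2)\cL .
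\end{equation}
Since $\frac12\Box|u|^2=|\pa_tu|^2-|\n u|^2-|Mu|^2+qF(u)$, we also have
\begin{gather}
\cL=\frac14\Box|u|^2-\frac{p-1}2F(u),\label{id2}\\
e+\frac1{2q}\Box|u|^2=\frac{p-1}{2q}h(u)+\frac2q|\pa_tu|^2,\label{id3}\\
|Mu|^2+\gamma\cL=e-\tr S+\frac1{p-1}\Box|u|^2,\qquad\gamma:=\frac4{p-1}-N+1\ge0.\label{id4}
\end{gather}

Let $a=t\,g(x/t)$, where $g$ is smooth and $Da$, $tD^2a$ are bounded. With $\xi^i=(-y_i,\mathbf e_i)$, one has $D^2a=t^{-1}\sum\pa_i\pa_kg(y)\,\xi^i\otimes\xi^k$. Thus the bounded function $\Phi(t)=\int(\pa_ta\,e+\n a\cdot j)\,dx$ satisfies
\begin{equation}\label{mor}
\Phi'=\int D^2a:\Theta\,dx,\qquad
D^2a:\Theta=\frac1t\sum_{i,k}\pa_i\pa_kg(y)\,\Gamma_iu\cdot\Gamma_ku-(\Box a)\cL .
\end{equation}
We shall often take
\begin{equation}\label{ridge}
g(y)=\varphi(\theta\cdot y),\qquad|\theta|=1,\quad0\le\varphi''\in C_c^\infty(\R).
\end{equation}

\begin{lemma}\label{lem:free}
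Let $\psi$ be a free solution.
\begin{enumerate}
\item[(i)] As $t\to\infty$, $\norm{\psi(t)}_{L^q}\to0$, and the image of $\frac12h(\psi)dx$ under $x\mapsto x/t$ converges weakly to an absolutely continuous measure on the unit ball, of mass $\frac12\norm{\vec\psi}_{\cH}^2$.
\item[(ii)] If $\psi$ has Schwartz data and $g\in C_c^\infty$, there is a free solution $\psi^g$ such that
\[
\norm{g(y)\pa_t^k\psi-\pa_t^k\psi^g}_{L^2}+\norm{\Gamma\pa_t^{k-1}\psi}_{L^2}\to0,\qquad k=1,2 .
\]
\item[(iii)] $\displaystyle\int_1^\infty\!\!\int_{|y|\le3}|\Gamma\psi|^2\,\frac{dx\,dt}t\lesssim\norm{\vec\psi}_{\cH}^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a component of mass $m$, the operator $e^{-it\cD}g(x/t)e^{it\cD}$ converges strongly in $L^2$ to the Fourier multiplier $g(-\xi/\sqrt{m^2+|\xi|^2})$. The argument of $g$ is a diffeomorphism of $\R^N$ onto the open unit ball. Moreover, $t\Gamma$ commutes with $\Box+M^2$. These facts, dispersion and the Riemann-Lebesgue lemma give (i) and (ii). For (iii), integrate \eqref{mor} with $F=0$ and $g$ as in \eqref{ridge}, where $\varphi''\ge1$ on $[-3,3]$ and $\theta=\mathbf e_1,\dots,\mathbf e_N$. The term containing $\cL=\frac14\Box|\psi|^2$ is bounded after integration by parts.
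\end{proof}

\section{Positivity of the energy-momentum tensor}\label{sec:3}

For a unit vector $\theta$, let
\[
\Theta^\theta=\begin{pmatrix}e&\theta\cdot j\\ \theta\cdot j&S(\theta,\theta)\end{pmatrix}.
\]

\begin{proposition}\label{prop:pos}
Let $u$ be a global solution and $A,L\ge1$. Let $\chi\ge0$ be a smooth function on $\R^{1+N}$ with $|D^k\chi|\le AL^{-k}$ for $k\le2$. Suppose that the set
\[
\Omega=\{(t,\theta\cdot x):(t,x)\in\supp\chi\}
\]
lies in $\{t\ge1\}$ and has diameter at most $AL$. Let $G$ map $\Omega$ to the nonnegative symmetric $2\times2$ matrices, with $|G|\le A$ and Lipschitz constant at most $A/L$. Then
\[
\iint\chi\,G(t,\theta\cdot x):\Theta^\theta\,dx\,dt\ge-CL^{1-\delta}.
\]
Here $\delta=\delta(p)>0$, and $C$ depends only on $A$, $\norm{\vec u}_{L^\infty\cH}$ and the equation.
\end{proposition}

\begin{proof}
We may assume that $\theta=\mathbf e_1$ and that $L$ is large.

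\emph{Step 1. Reductions.} It suffices to treat constant $G$, with some exponent $\delta_0\in(0,1)$. Indeed, take $\delta=\delta_0/3$ and a partition of unity in $(t,x_1)$ at scale $L^{1-\delta}$. It has $O(L^{2\delta})$ relevant members. Freezing $G$ on each of them costs $O(L^{1-\delta})$ in total, and each frozen term is at least $-CL^{1-\delta_0}$.

By diagonalization we may take $G=\xi\otimes\xi$ with $\xi=(\xi_0,\xi_1)$. We have
\[
\Theta^\theta(\xi,\xi)\ge(\xi_0^2-\xi_1^2)e-|\xi_0\xi_1|h(u).
\]
If $|\xi_1|\le c_0|\xi_0|$ with $c_0$ small, then \eqref{id3} bounds this from below by a constant multiple of $\Box|u|^2$, whose integral against $\chi$ is $O(L^{-1})$. It remains to consider $\xi=(-v,1)$ with $|v|\le1/c_0$. We must then bound $\iint\chi\Pi$ from below, where
\begin{equation}\label{Pi}
\Pi=S_{11}-2vj_1+v^2e=|\pa_1u+v\pa_tu|^2+(1-v^2)\cL .
\end{equation}

\emph{Step 2. Marginals.} For a function $g$ on $\R^{1+N}$ put $\mg{g}(t,s)=\int_{\R^{N-1}}g(t,s+vt,x')\,dx'$; there is no integration if $N=1$. If $\tilde\chi$ is $\chi$ or one of its first derivatives, the conservation laws give
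\[
\pa_t\mg{\tilde\chi\Theta^{0\beta}}+\pa_s\mg{\tilde\chi(\Theta^{1\beta}-v\Theta^{0\beta})}=\sum_{\alpha=0}^N\mg{\pa_\alpha\tilde\chi\,\Theta^{\alpha\beta}},\qquad0\le\beta\le N .
\]
Take $\tilde\chi=\chi$ and $\beta=0$, differentiate in $t$, and use these identities again to eliminate the time derivatives of the flux and of the right side. We find
\begin{equation}\label{marg}
\pa_t^2\mg{\chi e}=\pa_s^2\mg{\chi\Pi}+\pa_sr_1+r_2,\qquad\norm{r_1}_{L^1(\R^2)}\lesssim1,\quad\norm{r_2}_{L^1(\R^2)}\lesssim L^{-1}.
\end{equation}

Set $\ell=L^{1/12}$ and $\e=L^{-1/2}=\ell^{-6}$. Let
\[
\eta(t,s)=c\,\ell^{-2}\exp\Bigl(-\sqrt{1+(t^2+s^2)/\ell^2}\Bigr),\qquad\iint\eta=1,
\]
so that $|D^k\eta|\lesssim\ell^{-k}\eta$. Write $\overline g=\eta*\mg{\chi g}$, and put $\rho=\overline e$, $\sigma=\overline\Pi$. Moving derivatives onto $\eta$ and $\chi$, we obtain
\[
\Bigl|\overline{\Box|u|^2}\Bigr|\lesssim\ell^{-2}\,\overline h+r_3,\qquad r_3\ge0,\quad\norm{r_3}_{L^\infty}\lesssim L^{-1},\quad\norm{r_3}_{L^1(\R^2)}\lesssim1,
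\]
where $h=h(u)$. Therefore \eqref{id3}, \eqref{id2} and \eqref{Pi} imply
\begin{equation}\label{low}
\rho\ge c\,\overline h-\e,\qquad\sigma\ge-C\Bigl(\ell^{-2}\,\overline h+r_3+\overline{|u|^q}\Bigr).
\end{equation}

The function $m(t,s)=\int_{-\infty}^s\rho(t,s')\,ds'$ is smooth, and $|m|\le C_0$ with $C_0$ independent of $L$. Together with its derivatives, it decays exponentially as $|t|\to\infty$, uniformly in $s$. By \eqref{marg},
\begin{equation}\label{meq}
\pa_t^2m=\pa_s\sigma+r_4,\qquad\norm{r_4}_{L^1(\R\times I)}\lesssim1\quad\text{for intervals $I$ with }|I|\lesssim L .
\end{equation}

\emph{Step 3. Moving the hyperplanes.} For $w\in\R$, define
\[
Y(t,w)=\max_{z\in\R}\Bigl\{\int_w^zm(t,s)\,ds-\frac\e2(z-w)^2\Bigr\},
\]
and let $z(t,w)$ be the largest maximizer. It is upper semicontinuous, hence measurable. The first and second order conditions give $m(t,z)=\e(z-w)$ and $\rho(t,z)\le\e$. Thus
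\[
|z(t,w)-w|\le C_0/\e,\qquad(t,z(t,w))\in\cC:=\{\rho\le\e\}.
\]
Let $w_1<w_2$ and $z_i=z(t,w_i)$. Testing each of the two problems with the maximizer of the other gives $z_1\le z_2$. Since $\rho\ge-\e$,
\[
w_2-w_1=z_2-z_1-\frac1\e\int_{z_1}^{z_2}\rho\,ds\le2(z_2-z_1).
\]
Consequently, for every Borel function $g\ge0$,
\begin{equation}\label{push}
\iint g(t,z(t,w))\,dw\,dt\le2\iint_{\cC}g\,ds\,dt .
\end{equation}

Using $z(t,w)$ as a competitor at the times $t\pm\tau$, we get
\begin{multline*}
Y(t+\tau,w)+Y(t-\tau,w)-2Y(t,w)\\
\ge\int_w^{z(t,w)}\bigl(m(t+\tau,s)+m(t-\tau,s)-2m(t,s)\bigr)ds .
\end{multline*}
As $0\le Y\le\norm{m(t)}_{L^\infty}^2/2\e$, the function $Y(\cdot,w)$ is integrable, so the left side has integral zero in $t$. Divide by $\tau^2$, let $\tau\to0$, and use \eqref{meq}:
\[
\int\sigma(t,w)\,dt\ge\int\sigma(t,z(t,w))\,dt-\iint_{|s-w|\le C_0/\e}|r_4|\,ds\,dt .
\]
Integrate over $w\in I$, where $I$ is an interval of length $O(L)$ containing the $L$-neighborhood of the $s$-support of $\mg{\chi\Pi}$. The integral of $|\sigma|$ outside $\R\times I$ is $O(Le^{-cL/\ell})$. By \eqref{low} and \eqref{push},
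\begin{equation}\label{step3}
\iint\chi\Pi=\iint\sigma\ge-C\Bigl(\e^{-1}+L\ell^{-2}+\iint k\,|u|^q\,dx\,dt\Bigr),
\end{equation}
where $k(t,x)=\chi(t,x)\,(\eta*\mathbf 1_{\cC})(t,x_1-vt)\le A$.

\emph{Step 4. The tension is small on $\cC$.} The region $\{k\le1/\ell\}$ contributes $O(L/\ell)$ to the last integral. Let $Z\subset\R^{1+N}$ be a unit lattice cube containing a point $(t,x)$ with $k(t,x)>1/\ell$, and put $b=(t,x_1-vt)$. Then $\chi\ge1/(2\ell)$ on $Z$, and
\[
\frac1{A\ell}\le(\eta*\mathbf 1_{\cC})(b)\le\sup_{b'\in\cC}\eta(b'-b)^{1/2}\iint\eta^{1/2}\lesssim\ell\,\sup_{b'\in\cC}\eta(b'-b)^{1/2}.
\]
So there is $b'\in\cC$ with $\eta(b'-b)\gtrsim\ell^{-4}$. By \eqref{low},
\[
\ell^{-6}=\e\gtrsim\overline h(b')\gtrsim\ell^{-5}\iint_Zh .
\]
Condition \eqref{p1} gives the Sobolev embedding $H^1(Z)\subset L^q(Z)$ in dimension $N+1$. Hence
\[
\iint_Z|u|^q\lesssim\Bigl(\iint_Zh\Bigr)^{q/2}\lesssim\ell^{-(p-1)/2}\iint_Zh .
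\]
The sum over all such cubes is $O(L\ell^{-(p-1)/2})$. Thus \eqref{step3} proves the claim with $\delta_0=\frac1{12}\min(1,\frac{p-1}2)$.
\end{proof}

\section{The asymptotic distribution of energy}\label{sec:4}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Let $\Theta_\lambda(t,x)=\lambda^N\Theta(\lambda t,\lambda x)$. This family is bounded in $L^\infty_tL^1_x$. By \eqref{ext}, it is tight on bounded time intervals as $\lambda\to\infty$, and its weak limit points are matrix-valued measures supported in $\{|x|\le t\}$. Let $\Theta_\infty$ be a limit along a subsequence of $\lambda=2^k$. It is divergence free for $t>0$. Proposition \ref{prop:pos} with $L=\lambda$ shows that it is nonnegative.

Take $a=t\,g(x/t)$ with $g$ as in \eqref{ridge}. Fix a smooth nonincreasing $\zeta$ with $\zeta=1$ for $t\le1$ and $\zeta=0$ for $t\ge2$. Put
\[
\zeta_k(t)=\zeta(2^{-k-1}t)-\zeta(2^{-k}t),\qquad\Phi_k=-\int\zeta'(t)\,\Phi(2^kt)\,dt .
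\]
Apply Proposition \ref{prop:pos} with $L=2^k$, with $G$ equal to $2^k$ times the Hessian of $(t,s)\mapsto t\varphi(s/t)$, and with $\chi$ equal to $\zeta_k$ times a cutoff in $\theta\cdot y$ which is one on $\supp\varphi''$. By \eqref{mor},
\begin{equation}\label{incr}
\Phi_{k+1}-\Phi_k=\iint\zeta_k\,D^2a:\Theta\,dx\,dt\ge-C2^{-k\delta}.
\end{equation}
The sequence $\Phi_k$ is bounded, so it converges. Rescaling \eqref{incr}, we obtain $\iint\zeta_k\,D^2a:\Theta_\infty=0$ for all $k\in\mathbb Z$.

Choose $\varphi''>0$ on $[-1,1]$ and $\theta=\mathbf e_i$. Then $\Theta_\infty(\xi^i,\xi^i)=0$ for $i=1,\dots,N$. A nonnegative matrix with this property annihilates every $\xi^i$. Hence
\[
\Theta_\infty=(1,y)\otimes(1,y)\,\Theta_\infty^{00}.
\]
Now test the equation $\pa_t\Theta_\infty^{00}+\operatorname{div}(y\Theta_\infty^{00})=0$ against products of a function of $t$ and a function of $y$. It follows that $\Theta_\infty^{00}=dt\,d\mu(y)$ in the coordinates $(t,y)$, where $\mu\ge0$ lives on $\{|y|\le1\}$. Since $\pa_ta+y\cdot\n a=g(y)$,
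\[
\int\varphi(\theta\cdot y)\,d\mu(y)=\lim_{k\to\infty}\Phi_k .
\]
On $[-1,1]$, $\varphi$ can be any exponential. So $\mu$ is independent of the subsequence, and $\Theta_{2^k}\rightharpoonup\Theta_\infty$. The limit is dilation invariant, and therefore
\begin{equation}\label{conv}
\Theta_\lambda\rightharpoonup(1,y)\otimes(1,y)\,dt\,d\mu(y)\qquad\text{as }\lambda\to\infty .
\end{equation}
This proves the assertion on $S$. For $g\in C_c^\infty$, the time derivative of $\int g(x/t)(e,j)\,dx$ is $O(1/t)$, so the convergence of its averages implies its convergence. General $g$ are handled by \eqref{ext} and density.
\end{proof}

\begin{lemma}\label{lem:mass}
Let $h_\infty$ and $n_\infty$ be weak limit points, as $\lambda\to\infty$, of $\lambda^Nh(u)(\lambda\,\cdot)$ and $\lambda^N|Mu|^2(\lambda\,\cdot)$. Then
\[
h_\infty\le\frac{2q}{p-1}\,dt\,d\mu,\qquad n_\infty\le(1+\gamma)(1-|y|^2)\,dt\,d\mu .
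\]
\end{lemma}

\begin{proof}
The term $\Box|u|^2$ disappears in the limit, so \eqref{id3} gives the first bound. Passing to a subsequence, let $\cL_\infty$ be the corresponding limit of $\cL$. For $0<s<1$, \eqref{id1} with $\xi=(1,-sy)$ gives
\[
-\cL_\infty\le\frac{(1-s|y|^2)^2}{1-s^2|y|^2}\,dt\,d\mu\le(1-s|y|^2)\,dt\,d\mu .
\]
Let $s\to1$, and note that $n_\infty=(1-|y|^2)\,dt\,d\mu-\gamma\cL_\infty$ by \eqref{id4}.
\end{proof}

\section{Some lemmas away from the large atoms}\label{sec:5}

In this section we assume \eqref{p2}. Let $E_*>0$ be a small constant depending only on the equation. For a global solution $u$, define the finite set
\[
\cV=\{v:\ |v|<1,\ \mu(\{v\})\ge E_*\}.
\]
Fix $y_0\notin\cV$ with $|y_0|\le1$. Let $\chi_0$ be smooth, with $0\le\chi_0\le1$, $\chi_0=1$ on the closed unit ball and $\supp\chi_0\subset\{|y|<2\}$. We put
\[
\chi_r(y)=\chi_0\Bigl(\frac{y-y_0}r\Bigr),\qquad w_r=\chi_r(x/t)\,u .
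\]

\subsection{Estimates on dyadic time intervals}

\begin{lemma}\label{lem:block}
There is $r\in(0,1)$ such that
\begin{gather}
\limsup_{T\to\infty}\norm{w_r}_{L^q([T,2T];L^q)}\le C_1E_*^{1/2},\qquad
\limsup_{T\to\infty}\norm{w_r}_{L^q([T,2T];B_q^{1/2})}<\infty,\label{block}\\
\int_1^\infty\!\!\int_{|y-y_0|\le r}|\Gamma u|^2\,\frac{dx\,dt}t<\infty,\label{kato}
\end{gather}
where $C_1$ depends only on the equation.
\end{lemma}

\begin{proof}
\emph{Step 1.} We claim that, for all small $r$ and all $b>1$,
\begin{equation}\label{good}
\limsup_{T\to\infty}\ \min_{T\le t\le bT}\norm{\vec w_r(t)}_{\cH^{1/2}}^2\le C_2E_*,
\end{equation}
where $C_2$ depends only on the equation. If $\mu(\{y_0\})<E_*$, this follows from the first bound in Lemma \ref{lem:mass}.

Otherwise $|y_0|=1$. By the second bound, the mean of $\norm{w_r}_{L^2}^2$ over $[T,bT]$ is at most $Cr+o(1)$. By the equation, $\norm{\pa_t^2w_r}_{H^{-1}}\le C+o(1)$, with $C$ independent of $r$. An integration by parts in $t$ then shows that the mean of $\norm{\pa_tw_r}_{H^{-1}}^2$ is at most $Cr^{1/2}+o(1)$. Interpolation between $\cH^0$ and $\cH$ gives \eqref{good}.

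\emph{Step 2.} Fix $r_0<1$ for which \eqref{good} holds, and let $b=1+r_0/8$. For large $T$, let $t_*$ realize the minimum. The solution with data $\vec w_{r_0}(t_*)$ at time $t_*$ satisfies \eqref{small}. It coincides with $u$ where $|x-t_*y_0|+|t-t_*|<r_0t_*$, and in particular where $T\le t\le bT$ and $|y-y_0|\le r_0/2$. Covering $[T,2T]$ by finitely many such intervals, we get
\begin{equation}\label{rough}
\limsup_{T\to\infty}\norm{\chi(y)u}_{L^q([T,2T];B_q^{1/2})}<\infty\qquad\text{for all }\chi\in C_c^\infty(\{|y-y_0|<r_0/2\}).
\end{equation}
This gives the second part of \eqref{block} for $r\le r_1:=r_0/4$.

\emph{Step 3.} In \eqref{incr}, take $\varphi''\ge1$ on $[-3,3]$ and $\theta=\mathbf e_i$. Split the integral by $1=\chi_{r_1}(y)+(1-\chi_{r_1}(y))$. The second part is at least $-C2^{-k\delta}$ by Proposition \ref{prop:pos}. In the first part we use \eqref{mor}. The term containing $\cL$ is $O(2^{-k})$, by \eqref{id2}, integration by parts and \eqref{rough}. Thus
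\[
\iint\zeta_k\,\chi_{r_1}(y)\,|\Gamma_iu|^2\,\frac{dx\,dt}t\le\Phi_{k+1}-\Phi_k+C2^{-k\delta}.
\]
Summing over $k$ and $i$, we obtain \eqref{kato} for $r\le r_1$.

\emph{Step 4.} For smooth $\chi$ supported in $\{|y-y_0|\le r_1\}$,
\[
(\Box+M^2)(\chi(y)u)=\chi(y)f(u)-\frac2t\sum_i\pa_i\chi(y)\,\Gamma_iu+O(t^{-2})u .
\]
By Step 3, the last two terms tend to zero in $L^1([T,2T];L^2)$ as $T\to\infty$. Let $4r<r_1$ and $\chi=\chi_{2r}-\chi_{r/2}$. Then $|\chi f(u)|\lesssim|w_{r_1}|^{p-1}|\chi u|$. By \eqref{rough}, we can divide $[T,2T]$ into a bounded number of intervals on which $w_{r_1}$ is small in $L^q_{t,x}$. Hence \eqref{str} with $s=1/2$ and Lemma \ref{lem:mass} give
\begin{equation}\label{ann}
\limsup_{T\to\infty}\norm{\chi u}_{L^q([T,2T];L^q)}\le C\,\mu(\{0<|y-y_0|\le4r\})^{1/2},
\end{equation}
with $C$ independent of $r$. The right side tends to zero with $r$.

Since $\chi=1$ wherever $0<\chi_r<1$, we have $|\chi_rf(u)|\lesssim|w_r|^p+|\chi u|^p$. Let $t_*$ realize the minimum in \eqref{good} with $b=2$. For every interval $I$ with $t_*\in I\subset[T,2T]$,
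\[
\norm{w_r}_{L^q(I;L^q)}\lesssim E_*^{1/2}+\norm{w_r}_{L^q(I;L^q)}^p+\norm{\chi u}_{L^q(I;L^q)}^p+o(1),
\]
with a constant depending only on the equation. For small $r$, \eqref{ann} and a continuity argument yield the first part of \eqref{block}.
\end{proof}

\subsection{The linearized equation}

Fix this $r$, and define the symmetric matrix $V=f'(w_r)$. It is supported in $\{|y|\le3\}$ and equals $f'(u)$ on $\{|y-y_0|\le r\}$. Given $T$, let $I_k=[2^kT,2^{k+1}T]$ and
\[
\norm{g}_{\ell^2L^bX}^2=\sum_{k\ge0}\norm{g}_{L^b(I_k;X)}^2 .
\]

\begin{lemma}\label{lem:lin}
Let $T$ be large. For all data $\vec\psi(T)\in\cH$, the equation $(\Box+M^2)\psi=V\psi$ has a solution on $[T,\infty)$ such that $W(-t)\vec\psi(t)$ converges in $\cH$ and
\[
\norm{\vec\psi}_{L^\infty\cH}+\norm{\psi}_{\ell^2L^qB_q^{1/2}}+\norm{V\psi}_{\ell^2L^{q'}B_{q'}^{1/2}}
+\Bigl(\int_T^\infty\!\!\int_{|y|\le3}|\Gamma\psi|^2\,\frac{dx\,dt}t\Bigr)^{1/2}\le C\norm{\vec\psi(T)}_{\cH}.
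\]
The constant $C$ is independent of $T$.
\end{lemma}

\begin{proof}
Convolution with $|t|^{-2/q}$ maps $L^{q'}(I_l)$ to $L^q(I_k)$ with norm $O(2^{-|k-l|/q})$. This is the Hardy-Littlewood-Sobolev inequality if $|k-l|\le1$, and H\"older's inequality otherwise. So the convolution is bounded from $\ell^2L^{q'}$ to $\ell^2L^q$, uniformly in $T$. By \eqref{disp} and $TT^*$, the estimate \eqref{str} remains valid with $\ell^2L^q$ and $\ell^2L^{q'}$ in place of $L^q$ and $L^{q'}$ in time.

Let $b=q/(p-1)$. Since $p\ge2$,
\begin{gather*}
\norm{V}_{L^b}\lesssim\norm{w_r}_{L^q}^{p-1},\qquad[V]_b\lesssim\norm{w_r}_{L^q}^{p-2}[w_r]_q,\\
\norm{V\psi}_{L^{q'}}\le\norm V_{L^b}\norm\psi_{L^q},\qquad[V\psi]_{q'}\le\norm V_{L^b}[\psi]_q+[V]_b\norm\psi_{L^q}.
\end{gather*}
Equip $B_q^{1/2}$ with the norm $\norm\cdot_{L^q}+\alpha[\,\cdot\,]_q$, and $B_{q'}^{1/2}$ likewise. The second estimate in \eqref{disp} commutes with translations, so the Duhamel operator is bounded uniformly in $\alpha>0$. By \eqref{block}, the map
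\[
\psi\mapsto\int_T^t\cD^{-1}\sin((t-t')\cD)\,(V\psi)(t')\,dt'
\]
has norm at most $C_3E_*^{(p-1)/2}+C\alpha$ on $\ell^2L^qB_q^{1/2}$, where $C_3$ depends only on the equation. We fix $E_*$, and then $\alpha$, so that this is less than $1/2$. All assertions follow except the bound on $\Gamma\psi$.

Write $\psi$ as a free solution plus $\sum_{l\ge0}\psi_l$, where $\psi_l$ has zero data and source $\mathbf 1_{I_l}V\psi$. Lemma \ref{lem:free}(iii) covers the free part. Let $c_l=\norm{V\psi}_{L^{q'}(I_l;B_{q'}^{1/2})}$. Then $\norm{\vec\psi_l}_{L^\infty\cH}\lesssim c_l$, and $\psi_l$ is supported in $\{|x|\le3t,\ t\ge2^lT\}$. For $t\ge t_l:=2^{l+1}T$, the function $t\Gamma\psi_l$ solves the free equation, and its data at $t_l$ are $O(t_lc_l)$ in $\cH^0$. Therefore
\[
\norm{\Gamma\psi_l(t)}_{L^2}\lesssim2^{l-k}c_l\qquad\text{for }t\in I_k,\ k\ge l .
\]
Young's inequality for sequences finishes the proof.
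\end{proof}

Now let $a=t\,\chi_{r/2}(x/t)$ and $X=\pa_ta\,\pa_t-\n a\cdot\n$. Polarizing the quadratic part of $\Phi$, we define
\[
\mathcal I(t;w,\psi)=\int\Bigl\{\pa_ta\,(\pa_tw\cdot\pa_t\psi+\n w\cdot\n\psi+Mw\cdot M\psi)-\sum_i\pa_ia\,(\pa_tw\cdot\pa_i\psi+\pa_t\psi\cdot\pa_iw)\Bigr\}dx .
\]

\begin{lemma}\label{lem:pair}
Let $u_L$ be any free solution, let $\psi$ be as in Lemma \ref{lem:lin}, and put
\[
\mathcal B(t)=\mathcal I(t;u-u_L,\psi)-\int\pa_ta\,f(u)\cdot\psi\,dx .
\]
Then $|\mathcal B(t)-\mathcal B(T)|\le\e(T)\norm{\vec\psi(T)}_{\cH}$ for all $t\ge T$. Here $\e(T)$ is independent of $\psi$ and tends to zero as $T\to\infty$.
\end{lemma}

\begin{proof}
If $(\Box+M^2)w=g$, the computation leading to \eqref{mor} gives
\begin{multline}\label{bil}
\frac d{dt}\mathcal I(t;w,\psi)=\int\Bigl\{\frac2t\sum_{i,k}\pa_i\pa_k\chi_{r/2}(y)\,\Gamma_iw\cdot\Gamma_k\psi\\
-\frac{\Box a}2\bigl(\Box(w\cdot\psi)-g\cdot\psi-w\cdot V\psi\bigr)+g\cdot X\psi+V\psi\cdot Xw\Bigr\}dx .
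\end{multline}
We use this for $(w,g)=(u,f(u))$ and for $(w,g)=(u_L,0)$. The last two terms are pairings of $B_{q'}^{1/2}$ with $B_q^{-1/2}$. Both \eqref{bil} and the chain rule below are justified by regularization in $x$. Normalize $\norm{\vec\psi(T)}_{\cH}=1$, and integrate from $T$ to $t$.

The first term contributes $o(1)$ as $T\to\infty$, by \eqref{kato}, Lemma \ref{lem:free}(iii) and Lemma \ref{lem:lin}. The terms containing $\Box a=O(1/t)$ contribute $O(1/T)$. To see this, integrate $\Box(w\cdot\psi)$ by parts, and use the $L^q$ bounds on each $I_k$ for the other two.

For $w=u_L$, the remaining term is bounded by
\[
\norm{V\psi}_{\ell^2L^{q'}B_{q'}^{1/2}}\,\norm{Du_L}_{\ell^2L^qB_q^{-1/2}} .
\]
The second factor is controlled by the tail of a convergent series, so it is $o(1)$.

For $w=u$, we have $V=f'(u)$ on $\supp a$. The last two terms of \eqref{bil} then add up to
\[
\int X\bigl(f(u)\cdot\psi\bigr)dx=\frac d{dt}\int\pa_ta\,f(u)\cdot\psi\,dx-\int\Box a\,f(u)\cdot\psi\,dx .
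\]
The first term on the right is included in $\mathcal B$, and the second contributes $O(1/T)$.
\end{proof}

\section{Proof of the main results}\label{sec:6}

\subsection{Proof of Theorem \ref{thm:1}}

Write $\cV=\{v_1,\dots,v_J\}$ and $E_i=\mu(\{v_i\})$. By Lemma \ref{lem:bdd}, there are times $s_n\to\infty$ and a free solution $u_L$ such that $z=u-u_L$ satisfies
\begin{equation}\label{weak}
W(-s_n)\vec z(s_n)\rightharpoonup0\quad\text{in }\cH .
\end{equation}
Fix $y_0\notin\cV$ with $|y_0|\le1$, and use the notation of Section \ref{sec:5}.

We first show that $\mathcal B(s_n)\to0$ for fixed $T$ and $\psi$. Since $\psi$ scatters and $|\mathcal B(t)|\lesssim\norm{\vec\psi(t)}_{\cH}$, we may replace $\psi$ by a free solution with Schwartz data. The term containing $f(u)$ tends to zero by Lemma \ref{lem:free}(i). An integration by parts in $x$ gives
\[
\mathcal I(t;z,\psi)=\int(\pa_tz\cdot X\psi-z\cdot X\pa_t\psi)\,dx+O(1/t).
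\]
With $g=\chi_{r/2}$, we have $X=g(y)\pa_t-\n g(y)\cdot\Gamma$. Lemma \ref{lem:free}(ii) therefore yields
\[
\mathcal I(t;z,\psi)=(\vec z(t),\vec\psi^{\,g}(t))_{\cH}+o(1),
\]
which tends to zero along $s_n$ by \eqref{weak}.

It now follows from Lemma \ref{lem:pair} that $|\mathcal B(T)|\le\e(T)\norm{\vec\psi(T)}_{\cH}$ for all large $T$ and all data. If the data are supported in $\{|x/T-y_0|\le r/2\}$, where $a=t$, this reads
\begin{equation}\label{test}
\Bigl|(\vec z(T),\vec\psi(T))_{\cH}-\int f(u(T))\cdot\psi(T)\,dx\Bigr|\le\e(T)\norm{\vec\psi(T)}_{\cH}.
\end{equation}
Let $\chi=\chi_{r/4}(x/t)$. The choice $\vec\psi(T)=(0,\chi^2\pa_tz(T))$ gives $\norm{\chi\,\pa_tz(T)}_{L^2}\to0$. Hence, for each fixed $\tau$, the oscillation of $\chi z$ on $[T,T+\tau]$ tends to zero in $L^2$, and by interpolation in $L^q$. On the other hand, $\int_T^{2T}\norm{\chi z}_{L^q}^q\,dt\le C$ by \eqref{block} and \eqref{str}. So $\limsup_T\norm{\chi z(T)}_{L^q}^q\le C/\tau$ for every $\tau$, that is, $\norm{\chi z(T)}_{L^q}\to0$. Next take $\vec\psi(T)=\chi^2\vec z(T)$ in \eqref{test}:
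\[
\norm{\chi\vec z(T)}_{\cH}^2\lesssim\e(T)+T^{-2}+\norm{u(T)}_{L^q}^p\norm{\chi z(T)}_{L^q}\to0 .
\]

The point $y_0$ was arbitrary, and $u_L$ does not depend on it. By compactness and \eqref{ext}, we conclude that for every $\e>0$,
\begin{equation}\label{out}
\int_{\operatorname{dist}(x/t,\cV)\ge\e}\bigl(h(z)+|u|^q\bigr)dx\to0\qquad\text{as }t\to\infty .
\end{equation}
By a diagonal argument, this remains true with $\e=R(t)/2t$, for some $R(t)\to\infty$ with $R(t)=o(t)$. The functions
\[
\vec\phi_i(t)=\chi_0\bigl(2(x-v_it)/R(t)\bigr)\,\vec z(t)
\]
give the stated decomposition.

Let $\mu_L$ be the measure that Lemma \ref{lem:free}(i) associates with $u_L$. By \eqref{out}, $\mu=\mu_L$ outside $\cV$. Since $\mu_L$ has no atoms,
\begin{equation}\label{mu}
\mu=\mu_L+\sum_{i=1}^JE_i\,\delta_{v_i}.
\end{equation}
This gives the energy identity. Apply Theorem \ref{thm:3} with $g(y)=\chi_0((y-v_i)/\e)$, and let $\e\to0$. The contribution of $u_L$ vanishes in this limit, so $(E,P)(\vec\phi_i(t))\to E_i(1,v_i)$. Finally, the difference of two admissible choices of $u_L$ has an absolutely continuous limit measure carried by a finite set, and hence vanishes. \qed

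\subsection{Proof of Theorem \ref{thm:2}}

\emph{Step 1. Limits of translates.} Let $t_n\to\infty$ and $x_n\in\R^N$. Along a subsequence, $u(t_n+\cdot,x_n+\cdot)$ converges to some $U$, weakly in $\cH$ at each time and strongly in $C_{\rm loc}(\R,L^q_{\rm loc})$. The limit is a solution with $\vec U\in L^\infty(\R,\cH)$. By uniqueness, $\vec U\in C(\R,\cH)$.

Suppose that $U\ne0$. By \eqref{out}, we may assume that $x_n/t_n\to v\in\cV$. Let $\mu^+$ and $\mu^-$ be the measures of Theorem \ref{thm:3} for $U(t,x)$ and $U(-t,-x)$. We claim that
\begin{equation}\label{claim}
\mu^+=\mu^-=E(\vec U)\,\delta_v .
\end{equation}

\emph{Step 2. Proof of \eqref{claim}.} Fix a unit vector $\theta$, $\e\in(0,1)$ and $L\ge1$. Put
\begin{gather*}
\beta=\theta\cdot(y-v),\qquad\tau=t-t_n,\qquad s=\theta\cdot(x-x_n-v\tau),\\
a=\bigl(s^2+\e^2\tau^2+\e^2L^2\bigr)^{1/2}.
\end{gather*}
The weight $a$ is a convex function of $(t,\theta\cdot x)$. It satisfies $|D^ka|\le C_\e(L+|\tau|+|s|)^{1-k}$ for $k\le3$.

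Let $Z\in C_c^\infty(\R^2)$ be radial and nonincreasing, equal to one on the disc of radius $1/4$ and supported in the disc of radius $1/2$. Set $Z_\lambda=Z(\tau/\lambda,s/\lambda)$. Let $\chi\in C_c^\infty(\R^{1+N})$ satisfy $0\le\chi\le1$, $\chi=1$ for $|t|,|x|\le1$, and $\supp\chi\subset\{|t|,|x|\le2\}$. Set $\chi^L=\chi(\tau/L,(x-x_n)/L)$.

For large $n$, choose $20L=\lambda_0<\dots<\lambda_m=t_n$ with consecutive ratios in $[2,4]$. Then
\[
Z_{t_n}-\chi^L=(Z_{\lambda_0}-\chi^L)+\sum_{k<m}(Z_{\lambda_{k+1}}-Z_{\lambda_k}).
\]
Each term on the right is nonnegative, and Proposition \ref{prop:pos} applies to it at its own scale. Summing the errors and integrating by parts, we obtain
\begin{equation}\label{two}
\iint\chi^L\,D^2a:\Theta\,dx\,dt\le-\iint\Theta(Da,DZ_{t_n})\,dx\,dt+C_\e L^{-\delta},
\end{equation}
where $C_\e$ is independent of $n$ and $L$.

We rescale the integral on the right by $t_n$ and use \eqref{conv}. As $n\to\infty$, the first term on the right tends to
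\[
b(\e)=-\iint\frac d{dt}\bigl(\beta^2t^2+\e^2(t-1)^2\bigr)^{1/2}\ \frac d{dt}Z(t-1,\beta t)\,dt\,d\mu(y).
\]
The first factor of the integrand is bounded and tends to $|\beta|$ as $\e\to0$. The second factor has integral zero in $t$. Hence $b(\e)\to0$ as $\e\to0$.

By \eqref{id1} and \eqref{id2}, the left side of \eqref{two} consists of a nonnegative quadratic form in $Du$, and of terms which, after integration by parts, involve only $|u|^2$ and $F(u)$ on a bounded set. Its lower limit as $n\to\infty$ is therefore at least the same expression for $U$. We then let $L\to\infty$, and apply \eqref{conv} to $U$ in both time directions:
\[
\sum_\pm\iint_{\pm\tau>0}\chi(\tau,\tau y)\,\frac{d^2}{d\tau^2}\bigl((\beta^2+\e^2)\tau^2+\e^2\bigr)^{1/2}d\tau\,d\mu^\pm(y)\le b(\e).
\]
Restricting to $|\tau|\le1$, we see that each integral in $\tau$ is at least
\[
\frac{\beta^2+\e^2}{(\beta^2+2\e^2)^{1/2}}\ge\frac{|\beta|}{\sqrt2}.
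\]
Letting $\e\to0$, we get $\int|\theta\cdot(y-v)|\,d\mu^\pm=0$ for every $\theta$. This proves \eqref{claim}.

\emph{Step 3. Conclusion.} Apply Theorem \ref{thm:1} to $U$ in both time directions. By \eqref{mu} and \eqref{claim}, both free parts vanish, so $U$ is non-radiating with velocity $v$. If $E(\vec U)<E_*$, there would be no localized piece either. Then $\vec U(t)\to0$ in $\cH$, which forces $U=0$ by conservation of energy. Hence $E(\vec U)\ge E_*$, and in particular $\norm{\vec U(0)}_{\cH}\ge c>0$.

We now extract profiles. Suppose that $U^1,\dots,U^k$ and $x_n^1,\dots,x_n^k$ have been found, and let
\[
\vec r_n=\vec u(t_n)-\sum_{l\le k}\vec U^l(0,\cdot-x_n^l).
\]
If $r_n$ does not tend to zero in $L^q$, then Lieb's compactness theorem \cite{L} gives a subsequence and points $x_n^{k+1}$ such that $\vec r_n(\cdot+x_n^{k+1})$ has a nonzero weak limit. Necessarily $|x_n^{k+1}-x_n^l|\to\infty$ for $l\le k$. So this is also the weak limit of $\vec u(t_n,\cdot+x_n^{k+1})$, and Steps 1 and 2 provide $U^{k+1}$.

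By asymptotic orthogonality in $\cH$, the process stops after finitely many steps, say $k_0$. The Brezis-Lieb lemma \cite{BL} then gives
\[
E(\vec u)=\sum_{k\le k_0}E(\vec U^k)+\frac12\norm{\vec r_n}_{\cH}^2+o(1).
\]
Thus $k_0E_*\le E(\vec u)$. \qed

\subsection{Proof of Corollary \ref{cor}}

Suppose that $u$ is global. By Lemma \ref{lem:bdd}, the mean of $\int\Box|u|^2dx$ over $[0,T]$ tends to zero as $T\to\infty$.

(i) By \eqref{id2}, $K(u)=\int(2\tr S-\frac N2\Box|u|^2)\,dx$. Theorem \ref{thm:3} gives
\[
\lim_{T\to\infty}\frac1T\int_0^TK(u(t))\,dt=2\int|y|^2d\mu\ge0 .
\]
On the other hand, \cite[Lemma 5.2]{Mi}, which assumes no symmetry, states that under the hypotheses of (i) one has $K(u(t))<-N(d_\omega-E+\omega Q)<0$ for all $t$. This is a contradiction.

(ii) Here $\gamma=5-N$ and $\Sigma=M$. By \eqref{id4} and Theorem \ref{thm:3},
\begin{equation}\label{EQ}
\lim_{T\to\infty}\frac1T\int_0^T\bigl(\norm{Mu}_{L^2}^2+\gamma\norm{\pa_tu}_{L^2}^2\bigr)dt=(1+\gamma)E-\int|y|^2d\mu .
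\end{equation}
The integrand on the left is at least $2\sqrt\gamma\,|Q|$. So every global solution satisfies $(1+\gamma)E\ge2\sqrt\gamma\,|Q|$, which is the first assertion.

For a standing wave with $\omega^2=1/\gamma$, the integrand in \eqref{EQ} equals $2\sqrt\gamma\,|Q|$, and $\mu=E\delta_0$. Hence $(1+\gamma)E=2\sqrt\gamma\,|Q|$. Moreover, the stationary equation gives
\[
3\int F(\phi)\,dx=\norm{\n\phi}_{L^2}^2+(1-\omega^2)\norm{M\phi}_{L^2}^2>0 .
\]
For $\lambda>1$, the data $\lambda(\phi,i\omega M\phi)$ therefore satisfy
\[
(1+\gamma)E-2\sqrt\gamma\,|Q|=(1+\gamma)(\lambda^2-\lambda^3)\int F(\phi)\,dx<0,
\]
and their solutions blow up. Letting $\lambda\to1$ completes the proof. \qed

\appendix
\section{Boundedness of global solutions}\label{app}

We prove Lemma \ref{lem:bdd}. The first half of the argument is due to Cazenave \cite{Ca}; see also \cite[Appendix A]{Mi}. The function $g(t)=\norm{u(t)}_{L^2}^2$ satisfies
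\begin{equation}\label{conc}
g''=(p+3)\norm{\pa_tu}_{L^2}^2+(p-1)\bigl(\norm{\n u}_{L^2}^2+\norm{Mu}_{L^2}^2\bigr)-2qE .
\end{equation}
Suppose that $g>C|E|$ and $g'>0$ at some time, with $C$ large. Then both inequalities persist, $g\to\infty$, and $gg''\ge\frac{p+3}4(g')^2$. The function $g^{-(p-1)/4}$ is then positive and concave on a half-line and tends to zero, which is impossible. Thus $g$ is bounded. Testing \eqref{conc} against translates of a bump function, we obtain
\[
\sup_{t\ge0}\int_t^{t+1}\norm{\vec u(t')}_{\cH}^2\,dt'<\infty .
\]

By \eqref{p1} and the Sobolev inequality in dimension $N+1$, the norms $\norm u_{L^q([t,t+1];L^q)}$ are bounded as well. Hence $[t,t+1]$ splits into a bounded number of intervals on which this norm is small. On each of them, \eqref{str} and \eqref{nl} give $\sup\norm{\vec u}_{\cH}\lesssim\inf\norm{\vec u}_{\cH}$. Together with the averaged bound, this proves the lemma. \qed

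\end{document}
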